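\documentclass{amsart}
\usepackage{amssymb,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\title[Observability with non-periodic potentials]{Observability of Schr\"odinger equations with non-periodic potentials in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Schr\"odinger equation on $\R^2$, with a bounded uniformly continuous potential or a bounded alloy-type potential, is observable from a uniformly continuous function if and only if that function is relatively dense. The observation time is arbitrary, and neither periodicity nor geometric control is assumed. As a consequence we obtain a spectral inequality whose constant does not depend on the energy. Some regularity of the potential is needed: in every dimension $d\ge2$ we construct a bounded potential for which observability from a periodic open set fails, with any loss of derivatives. For fractional equations boundedness is enough, which settles a problem of Green and Kleinhenz. The main proof follows one wave packet, chosen by averaging, and ends with unique continuation for a one dimensional equation with a time dependent potential.
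\end{abstract}
\maketitle

\section{Introduction}

Let $V$ be a bounded real function on $\R^d$, put $H=-\Delta+V$, and let $u$ solve
\begin{equation}\label{e:schro}
iu_t=Hu,\qquad u(0)=f.
\end{equation}
Given $a:\R^d\to[0,1]$, we call \eqref{e:schro} \emph{observable from $a$ in time $T$} if there is $C$ such that, for all $f\in L^2$,
\begin{equation}\label{e:ob}
\norm{f}_{L^2}^2\le C\int_0^T\!\!\int_{\R^d}a(x)|u(t,x)|^2\,dx\,dt .
\end{equation}
The function $a$ is \emph{relatively dense} if, for some $L,\eta>0$, its average over every cube of side $L$ is at least $\eta$. It satisfies the \emph{geometric control condition} (GCC) if the same holds for line segments of length $L$. Green and Kleinhenz \cite{GK26} proved observability for $V=0$ under a condition lying between these two. They asked whether relative density is enough when $a$ is uniformly continuous. We study this question in the presence of a potential.

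Under the GCC, a wave of frequency $\lambda$ is observed in time $O(\lambda^{-1})$, before the potential can act. Without the GCC, a wave may travel along a channel where $a=0$, and it is observed only because it spreads sideways. Spreading takes a time of order one, so the potential competes with it on equal terms. To our knowledge it was not known whether even a periodic array of small discs observes \eqref{e:schro} for a general smooth non-periodic $V$.

We work with the following class of potentials.

\begin{definition}\label{d:regular}
A bounded real function $V$ on $\R^2$ is \emph{regular} if there are a lattice $\Lambda\subset\R^2$ and a modulus of continuity $\mu$ such that
\[
\int_{\R^2/\Lambda}\ \sup_{n\in\Lambda}|V(x+n+h)-V(x+n)|\,dx\le\mu(|h|),\qquad h\in\R^2 .
\]
\end{definition}

Every bounded uniformly continuous potential is regular, and so is every bounded periodic one. So is every alloy-type potential $\sum_{n\in\Lambda}q_nv_0(x-n)$ with $(q_n)$ bounded and $v_0$ bounded and compactly supported. For the last example one may take $\mu(\delta)=\sup_n|q_n|\sup_{|h|\le\delta}\norm{v_0(\cdot+h)-v_0}_{L^1}$.

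\begin{theorem}\label{thm:main}
Let $V$ be regular and let $a:\R^2\to[0,1]$ be uniformly continuous. The following are equivalent.
\begin{itemize}
\item[(i)] $a$ is relatively dense.
\item[(ii)] \eqref{e:schro} is observable from $a$ in some time.
\item[(iii)] \eqref{e:schro} is observable from $a$ in every time $T>0$.
\end{itemize}
The constant in \eqref{e:ob} depends only on $T$, $\norm V_{L^\infty}$, $\Lambda$, $\mu$, $L$, $\eta$ and the modulus of continuity of $a$.
\end{theorem}

In particular, one may observe from any union of discs of a fixed radius whose centers come within a bounded distance of every point. We record two consequences.

\begin{corollary}\label{c:main}
Let $V$ be regular and let $a:\R^2\to[0,1]$ be uniformly continuous and relatively dense.
\begin{itemize}
\item[(a)] There are $c,\delta>0$, depending only on the parameters in Theorem \ref{thm:main}, such that for every $\lambda\in\R$,
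\[
c\norm f_{L^2}^2\le\int_{\R^2}a|f|^2\,dx,\qquad f\in\operatorname{Ran}\mathbf 1_{[\lambda-\delta,\lambda+\delta]}(H).
\]
\item[(b)] If $\inf V>0$, then solutions of $\psi_{tt}+H\psi+a\psi_t=0$ satisfy
\[
\norm{(\psi,\psi_t)(t)}_{H^1\times L^2}\le C(1+t)^{-1/2}\norm{(\psi,\psi_t)(0)}_{H^2\times H^1}.
\]
\end{itemize}
\end{corollary}

For an Anderson model with bounded couplings, the constants in (a) are uniform in both the energy and the configuration. For constant $V$, Theorem \ref{thm:main} and part (b) answer the planar case of \cite[Question 1]{GK26}, and that of \cite[Question 2]{GK26} for the Klein--Gordon equation with uniformly continuous damping.

Our second result shows that all of these conclusions can fail when $V$ is only bounded.

\begin{theorem}\label{thm:counter}
Let $d\ge2$, $0<\ell<2\pi$, and $E=\{x\in\R^d: x_1,x_2\in(0,\ell)+2\pi\mathbb Z\}$. There are a real $V\in C^\infty\cap L^\infty$, numbers $\lambda_N\to\infty$, and $f_N\in C_c^\infty(\R^d)$ such that
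\[
\norm{f_N}_{L^2}=1,\qquad f_N=0\text{ on }E,\qquad\norm{(H-\lambda_N^2)f_N}_{L^2}\le\lambda_N^{-N}.
\]
If $a$ vanishes outside $E$, then \eqref{e:ob} fails for every $T$, even with $\norm f_{H^{-k}}^2$ on the left for any $k$. After a constant is added to make $\inf V>0$, the damped equation in Corollary \ref{c:main}(b) has no polynomial rate of decay.
\end{theorem}

The set $E$ is open and periodic, and its density can be arbitrarily close to $1$. The construction sends two families of beams through perpendicular channels. Where they cross, the potential oscillates at the difference of their wave vectors. It scatters each family into the other at the rate needed to cancel the sideways spreading.

This phenomenon is particular to the Schr\"odinger exponent.

\begin{theorem}\label{thm:frac}
Let $V$ be any bounded real function and let $a:\R^d\to[0,1]$ be uniformly continuous. The equation $iu_t=(-\Delta)^{\frac{\beta+1}2}u+Vu$ is observable from $a$ in every time $T>0$ in each of the following cases.
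\begin{itemize}
\item[(i)] $0<\beta<1$, $d\ge1$, and $a$ satisfies the GCC.
\item[(ii)] $\beta>1$, $d=2$, and $a$ is relatively dense.
\end{itemize}
\end{theorem}

In \cite[Remark 2.4]{GK26}, case (i) is reduced to a low frequency resolvent estimate, which is left there as an open problem. We prove that estimate in Proposition \ref{p:low}.

Theorem \ref{thm:main} has two limitations. Its proof needs the transversal variable to be one dimensional, so it says nothing about $d\ge3$. It also needs $a$ to be bounded below on discs of a fixed size. We have not been able to answer the following question, even for $V=0$.

\begin{question}
Does Theorem \ref{thm:main} hold for every measurable $a:\R^2\to[0,1]$?
\end{question}

\subsection{Literature Review}
For the free equation, relative density is necessary in all dimensions and sufficient on the line \cite{HWW22,MPS21}. Su, Sun and Yuan \cite{SSY25} extended the one dimensional result to arbitrary times and bounded continuous potentials. For $d\ge2$ and uniformly continuous $a$, the GCC is sufficient \cite{BJ16,Tau23}. Sets that become dense at finer and finer scales near infinity are treated in \cite{LBY26}.

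The closest earlier results are periodic. On $\T^2$, every nonempty open set is observing for smooth potentials \cite{BZ12} and for $L^2$ potentials \cite{BBZ13}; see \cite{AM14,BZh25} for higher dimensions. These results transfer to periodic sets in $\R^d$ \cite{Wun17,Tau23}. Le Balc'h and Martin \cite{LBM23} treat measurable periodic sets in the plane with bounded periodic potentials. The transfer requires $V$ and $a$ to have a common lattice of periods. The comb GCC of \cite{GK26} allows some non-periodic $a$, with $V=0$. For non-periodic potentials, the scale-free spectral inequality of \cite{NTTV20} holds on all of $(-\infty,\lambda]$ and for all bounded $V$, with a constant of size $e^{-C\sqrt\lambda}$.

We use several known ideas.
\begin{itemize}
\item A transversal Schr\"odinger equation with an averaged potential governs high frequencies on the torus \cite{AM14,BZ12}. In our setting the averaged potential and the averaged observation depend on time, and do so only measurably.
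\item Recentering and passing to a limit is in the spirit of the limit operator method \cite{RRS04}.
\item Lemma \ref{l:approx} is Zygmund's argument \cite{Zyg74}, used as in \cite{BBZ13,LBM23}.
\item Treating low frequencies through the heat equation follows \cite{SSY25}. Holomorphic extension in time is used in \cite{BZh25}.
\item Section \ref{s:unique} combines a propagation of regularity, as in \cite{DGL06}, with a classical Carleman argument \cite{SS87}.
\item The coupling in Theorem \ref{thm:counter} is Bragg resonance, familiar from periodic spectral theory \cite{FKT91}.
\item Proposition \ref{p:low} rests on the antilocality of fractional powers of the Laplacian, which goes back to Riesz \cite{Rie38}.
\end{itemize}

\subsection{Paper Outline}
Section \ref{s:plane} reduces Theorem \ref{thm:main} to two propositions, on the existence and on the vanishing of a transversal profile. They are proved in Sections \ref{s:limit} and \ref{s:unique}. Theorem \ref{thm:counter} is proved in Section \ref{s:counter} and Theorem \ref{thm:frac} in Section \ref{s:frac}. The appendix derives Corollary \ref{c:main}.

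\section{The planar case}\label{s:plane}

Adding a constant to $V$ multiplies $u$ by a phase, so in Sections \ref{s:plane}--\ref{s:unique} we assume $1\le V\le M$. We fix $T>0$. We write $\norm\cdot$ for the $L^2$ norm in space and $\norm\cdot_T$ for the norm of $L^2((0,T)\times\R^2)$. The \emph{parameters} are the quantities listed in Theorem \ref{thm:main}, and constants may depend on them.

\subsection{Preparatory Lemmas}

\begin{lemma}\label{l:b}
Let $a:\R^d\to[0,1]$ be uniformly continuous and relatively dense. There are $r,L_1>0$ and a smooth $b:\R^d\to[0,1]$ such that $b^2\le Ca$ and every ball of radius $L_1$ contains a ball of radius $r$ on which $b=1$. The numbers $r,L_1,C$ and bounds for all derivatives of $b$ depend only on $d,L,\eta$ and the modulus of continuity of $a$.
\end{lemma}

\begin{proof}
In each cube of a grid of side $L$ choose a point $p$ with $a(p)\ge\eta$. For suitable $r$ we have $a\ge\eta/2$ on each $B(p,3r)$. Mollify the indicator of $\bigcup_pB(p,2r)$ at scale $r$, and take $L_1=\sqrt dL+r$.
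\end{proof}

The next lemma is the only place where Definition \ref{d:regular} is used.

\begin{lemma}\label{l:approx}
Let $V$ be regular and $\ep>0$. There is a smooth $V^\ep$ with $1\le V^\ep\le M$, whose derivatives are bounded in terms of $\ep$ and the parameters, such that every solution of \eqref{e:schro} satisfies $\norm{(V-V^\ep)u}_T\le\ep\norm f$.
\end{lemma}

\begin{proof}
We first show that for $\Lambda$-periodic $W\ge0$,
\begin{equation}\label{e:zyg}
\int_0^T\!\!\int_{\R^2}W|e^{it\Delta}f|^2\,dx\,dt\le C\norm W_{L^2(\R^2/\Lambda)}\norm f^2 .
\end{equation}
Let $\Lambda^*$ be the dual lattice. By the Bloch decomposition it suffices to prove the same bound on a fundamental cell, uniformly in $\kappa\in\R^2$, for
\[
g=\sum_{k\in\kappa+\Lambda^*}c_ke^{i(k\cdot x-t|k|^2)},
\]
with $\sum|c_k|^2$ in place of $\norm f^2$. Let $g_j$ be the part of the sum with $j\le|k|^2<j+1$. Choose an integrable $\chi\ge\mathbf 1_{[0,T]}$ whose Fourier transform is supported in $[-1,1]$. Orthogonality in $t$ gives $\int\chi|g|^2\,dt\le C\sum_j\int\chi|g_j|^2\,dt$ for every $x$. By Cauchy--Schwarz, it remains to show that
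\begin{equation}\label{e:L4}
\norm{|g_j(t)|^2}_{L^2(\R^2/\Lambda)}\le C\sum_{j\le|k|^2<j+1}|c_k|^2 .
\end{equation}
Fix $\zeta\in\Lambda^*\setminus\{0\}$. If two frequencies of $g_j$ differ by $\zeta$, their midpoint $m$ satisfies
\[
|m\cdot\zeta|\le\tfrac12,\qquad j\le|m|^2+\tfrac14|\zeta|^2\le j+1 .
\]
The first condition bounds the component of $m$ along $\zeta$. The second then confines the modulus of the other component to an interval of bounded length. So there are $O(1)$ such pairs, and Parseval's identity gives \eqref{e:L4}.

Duhamel's formula, Minkowski's inequality and \eqref{e:zyg} now give
\[
\norm{W^{1/2}u}_T\le C(1+MT)\norm W_{L^2(\R^2/\Lambda)}^{1/2}\norm f .
\]
Let $V^\ep$ be the mollification of $V$ at a scale $\delta$. By Definition \ref{d:regular}, $|V-V^\ep|$ is bounded by a periodic function $\Omega\le M$ with $\norm\Omega_{L^1(\R^2/\Lambda)}\le\mu(\delta)$. Take $W=\Omega^2$, so that $\norm W_{L^2}^2\le M^3\mu(\delta)$, and choose $\delta$ small.
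\end{proof}

We will use the following heat observability estimate \cite{DWZ20}. If every ball of radius $L_1$ contains a ball of radius $r$ on which $b=1$, then
\begin{equation}\label{e:heat}
\norm{e^{-H}f}^2\le C\int_0^1\norm{be^{-sH}f}^2\,ds,
\end{equation}
where $C$ depends only on $r$, $L_1$ and $\norm V_{L^\infty}$.

We call $(V_n,b_n,u_n)$ an \emph{unobserved sequence} if the $V_n$ are regular and the $b_n$ are as in Lemma \ref{l:b}, all with the same parameters, and
\[
u_n=e^{-itH_n}f_n,\qquad H_n=-\Delta+V_n,\qquad\norm{f_n}=1,\qquad\norm{b_nu_n}_T\to0 .
\]

\begin{lemma}\label{l:low}
An unobserved sequence satisfies $\sup_t\norm{u_n(t)}_{H^{-2}}\to0$.
\end{lemma}

\begin{proof}
The function $\zeta\mapsto b_ne^{-i\zeta H_n}f_n$ is holomorphic in the lower half plane, continuous up to the boundary, and of norm at most $1$. By subharmonicity, for $s>0$,
\[
\log\norm{b_ne^{-sH_n}f_n}\le\int_0^T\log\norm{b_nu_n(t)}\,\frac{s\,dt}{\pi(s^2+t^2)}\longrightarrow-\infty .
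\]
Dominated convergence and \eqref{e:heat} give $\norm{e^{-H_n}f_n}\to0$. For any $R\ge1$ the spectral theorem gives $\norm{H_n^{-1}f_n}\le R^{-1}+e^R\norm{e^{-H_n}f_n}$, so $\norm{H_n^{-1}f_n}\to0$. Finally, $\norm{u_n(t)}_{H^{-2}}\le C\norm{H_n^{-1}u_n(t)}=C\norm{H_n^{-1}f_n}$.
\end{proof}

\subsection{Transversal profiles}
Let $\mathcal B$ be the space of bounded measurable functions on $(0,T)\times\R$ whose derivatives of every order in the second variable $y$ are bounded. These functions act by multiplication on $L^2((0,T);H^{-1}_\loc(\R))$.

\begin{definition}\label{d:profile}
A distribution $w\in L^2((0,T);H^{-1}_\loc(\R))$ is a \emph{transversal profile} if the following hold.
\begin{itemize}
\item[(P1)] $G:=iw_t+w_{yy}$ belongs to $L^2((0,T);H^{-1}_\loc(\R))$.
\item[(P2)] There are $q_j\in\mathcal B$ with $|q_j|\le M$ and $q_jw\to G$ in distributions.
\item[(P3)] There are $\mathsf b\in\mathcal B$ and $c,L_1>0$ such that $\mathsf bw=0$ and $\int_{-L_1}^{L_1}\mathsf b(t,y)\,dy\ge c$ for almost every $t$.
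\end{itemize}
\end{definition}

Condition (P2) replaces an equation $G=qw$. That product is not yet defined, since $q$ would be only bounded and $w$ is only a distribution.

\begin{proposition}\label{p:limit}
If an unobserved sequence exists, then there is a nonzero transversal profile.
\end{proposition}

\begin{proposition}\label{p:unique}
Every transversal profile is zero.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Propositions \ref{p:limit} and \ref{p:unique}]
Suppose that, for some choice of the parameters, no constant works in \eqref{e:ob} for all regular $V$ and relatively dense $a$. Lemma \ref{l:b} then produces an unobserved sequence, and the two propositions contradict each other. This proves that (i) implies (iii), with the stated dependence of the constant. Clearly (iii) implies (ii).

Suppose (i) fails. Then there are squares $K_n$, with side $n$ and center $c_n$, such that $\int_{K_n}a\le1/n$. Take $f=\varphi(\cdot-c_n)$ for a fixed nonzero $\varphi\in C_c^\infty$. The solution is bounded in $H^2\subset L^\infty$, uniformly in $n$ and $t$. Since $[H,x_j]=-2\p_j$, it also satisfies $\norm{|x-c_n|u(t)}\le C(1+|t|)$. Hence
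\[
\int a|u(t)|^2\,dx\le Cn^{-1}+C(1+|t|)^2n^{-2},
\]
and (ii) fails.
\end{proof}

\section{Proof of Proposition \ref{p:limit}}\label{s:limit}

The mass of $u_n$ may be spread over more and more wave packets, so every fixed recentering may converge weakly to zero. We therefore normalize by the amplitude of a single packet. We choose that packet so that everything near it is controlled by its amplitude. The control is in a norm that loses only one transversal derivative, which is the amount Section \ref{s:unique} can recover.

\subsection{Averaging over moving frames}
For $x_0\in\R^2$ and $\xi\ne0$, let $\theta=\xi/|\xi|$ and let $\theta^\perp$ be its rotation by $\pi/2$. For a function $g(t,x)$ define
\[
(\Gamma_{x_0,\xi}g)(t,z,y)=e^{-i(x\cdot\xi-t|\xi|^2)}g(t,x),\qquad x=x_0+2t\xi+z\theta+y\theta^\perp .
\]
By Galilean and rotation invariance, $\Gamma_{x_0,\xi}$ commutes with $i\p_t+\Delta$. Put
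\[
Q=(1+\p_z)^2(1+\p_y),\qquad\varrho(z,y)=(1+z^2+y^2)^{-2}.
\]
The operator $Q$ is invertible on tempered distributions. Let $X$ be the Hilbert space of all $h=Qg$ with $\norm h_X:=\norm{\varrho^{1/2}g}_T<\infty$.

We write $\ip\cdot\cdot$ for the bilinear pairing in $(z,y)$. Fix a real radial $\varphi\in C_c^\infty(\R^2)$ with $\norm\varphi=1$, and set
\[
\mathcal N(h)=\int_0^T|\ip{h(t)}\varphi|^2\,dt .
\]

\begin{lemma}\label{l:average}
For $g\in L^2((0,T)\times\R^2)$ and $R\ge1$,
\begin{align}
\iint\norm{\Gamma_{x_0,\xi}g}_X^2\,dx_0\,d\xi&\le C\norm g_T^2,\label{e:avX}\\
\iint\mathcal N(\Gamma_{x_0,\xi}g)\,dx_0\,d\xi&=4\pi^2\norm g_T^2,\label{e:avN}\\
\iint_{|\xi|\le R}\mathcal N(\Gamma_{x_0,\xi}g)\,dx_0\,d\xi&\le C_R\int_0^T\norm{g(t)}_{H^{-2}}^2\,dt .\label{e:avlow}
\end{align}
\end{lemma}

\begin{proof}
Changing $x_0$ translates $\Gamma_{x_0,\xi}g$ in $(z,y)$. So the $x_0$ integral in \eqref{e:avX} equals $\norm\varrho_{L^1}\norm{Q^{-1}\Gamma_{0,\xi}g}_T^2$. The map $\Gamma_{0,\xi}$ sends the frequency $k$ to $(k\cdot\theta-|\xi|,k\cdot\theta^\perp)$. By Plancherel's theorem it suffices to bound
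\[
\int_{\mathbb S^1}\int_0^\infty\frac{\rho\,d\rho}{(1+(\rho-k\cdot\theta)^2)^2}\ \frac{d\theta}{1+(k\cdot\theta^\perp)^2}
\]
uniformly in $k$. The inner integral is at most $C(1+|k|)$, and the integral of $(1+(k\cdot\theta^\perp)^2)^{-1}$ over $\mathbb S^1$ is at most $C(1+|k|)^{-1}$. This proves \eqref{e:avX}.

Since $\varphi$ is radial,
\[
\int\mathcal N(\Gamma_{x_0,\xi}g)\,dx_0=\frac1{4\pi^2}\int_0^T\!\!\int|\hat g(t,k)|^2|\hat\varphi(k-\xi)|^2\,dk\,dt .
\]
Integrating over all $\xi$ gives \eqref{e:avN}. The rapid decay of $\hat\varphi$ gives \eqref{e:avlow}.
\end{proof}

\subsection{Choice of the wave packet}
Let $(V_n,b_n,u_n)$ be unobserved. Let $V_n^j$ be given by Lemma \ref{l:approx} with $\ep=4^{-j}$, and put $\kappa_n=\norm{b_nu_n}_T+1/n$. Writing $\Gamma=\Gamma_{x_0,\xi}$, define
\begin{align*}
S_n(x_0,\xi)={}&\norm{\Gamma u_n}_X^2+\norm{\Gamma(V_nu_n)}_X^2+\kappa_n^{-2}\norm{\Gamma(b_nu_n)}_X^2\\
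&+\sum_{j\ge1}4^j\norm{\Gamma((V_n-V_n^j)u_n)}_X^2 .
\end{align*}
By \eqref{e:avX}, $\iint S_n\le C_0$ for some $C_0$ independent of $n$. By \eqref{e:avN}, \eqref{e:avlow} and Lemma \ref{l:low}, there are $R_n\to\infty$ such that, for large $n$,
\[
\iint_{|\xi|\ge R_n}\mathcal N(\Gamma u_n)\,dx_0\,d\xi\ge T .
\]
Comparing the two integrals, we find $(x_n,\xi_n)$ with $|\xi_n|\ge R_n$ such that, for $\Gamma_n=\Gamma_{x_n,\xi_n}$,
\[
\alpha_n^2:=\mathcal N(\Gamma_nu_n)>0,\qquad S_n(x_n,\xi_n)\le(2C_0/T)\,\alpha_n^2 .
\]
Set $v_n=\alpha_n^{-1}\Gamma_nu_n$ and $F_n=\alpha_n^{-1}\Gamma_n(V_nu_n)$. For a function $c_n$ on $\R^2$, write
\[
\tilde c_n(t,z,y)=c_n(x_n+2t\xi_n+z\theta_n+y\theta_n^\perp).
\]
Then $(i\p_t+\Delta)v_n=F_n$, $\mathcal N(v_n)=1$, and
\begin{equation}\label{e:bounds}
\norm{v_n}_X+\norm{F_n}_X\le C,\quad\norm{F_n-\tilde V_n^jv_n}_X\le C2^{-j},\quad\norm{\tilde b_nv_n}_X\le C\kappa_n .
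\end{equation}

\subsection{Passing to the limit}
Along a subsequence, $v_n\rightharpoonup v$ and $F_n\rightharpoonup F$ in $X$, and $(i\p_t+\Delta)v=F$. For a Schwartz function $\phi$, the equation and \eqref{e:bounds} give
\[
\norm{\ip{v_n}\phi}_{H^1(0,T)}\le p(\phi),
\]
where $p$ is a continuous seminorm on the Schwartz space that does not depend on $n$. The embedding $H^1(0,T)\subset C([0,T])$ is compact. Hence $v$ is continuous in $t$ with values in tempered distributions, and
\begin{equation}\label{e:uniform}
\sup_{0\le t\le T}|\ip{v_n(t)-v(t)}\phi|\to0 .
\end{equation}
Bounded subsets of the Schwartz space are precompact, so \eqref{e:uniform} is uniform for $\phi$ in such a set. In particular $\mathcal N(v)=1$.

Let $c_n$ be either $b_n$, or $V_n^j$ for a fixed $j$. Each derivative of $\tilde c_n$ in $(z,y)$ is bounded uniformly in $n$. After a diagonal extraction, $\tilde c_n$ and all these derivatives converge weak-$*$ in $L^\infty$. Call the limit $\tilde c$. Since
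\[
\p_z\tilde c_n=\frac1{2|\xi_n|}\p_t\tilde c_n\to0
\]
in distributions, $\tilde c$ does not depend on $z$. Thus $\tilde c\in\mathcal B$.

We claim that $\tilde c_nv_n\to\tilde cv$ in distributions. Let $\Psi$ be a test function on $(0,T)\times\R^2$. The functions $\tilde c_n(t)\Psi(t)$ form a bounded subset of the Schwartz space, so $\int\ip{v_n-v}{\tilde c_n\Psi}\,dt\to0$ by \eqref{e:uniform}. Next write $v=Qg$ with $g\in L^2_\loc$, and move $Q$ onto $\tilde c_n\Psi$. Weak-$*$ convergence of the derivatives gives $\int\ip v{\tilde c_n\Psi}\,dt\to\int\ip v{\tilde c\Psi}\,dt$. This proves the claim.

Let $q_j$ and $\mathsf b$ be the limits of $\tilde V_n^j$ and $\tilde b_n$. Then $|q_j|\le M$, and \eqref{e:bounds} gives
\begin{equation}\label{e:limit}
\norm{F-q_jv}_X\le C2^{-j},\qquad\mathsf bv=0 .
\end{equation}
By Lemma \ref{l:b}, the integral of $\tilde b_n(t)$ over $[-L_1,L_1]^2$ is at least $\pi r^2$ for every $t$. Therefore $\int_{-L_1}^{L_1}\mathsf b(t,y)\,dy\ge\pi r^2/(2L_1)$ for almost every $t$.

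\subsection{Removing the longitudinal variable}
Since $v\ne0$, there are $t_0\in(0,T)$ and test functions $\psi_0(z)$, $\phi_0(y)$ with $\ip{v(t_0)}{\psi_0\otimes\phi_0}\ne0$. Let $\psi(t)=e^{-i(t-t_0)\p_z^2}\psi_0$, which is a smooth curve in the Schwartz space. Define
\[
w=\int v\,\psi\,dz,\qquad G=\int F\,\psi\,dz .
\]
If $h=Qg$, then $\int h\psi\,dz=(1+\p_y)\int g\,(1-\p_z)^2\psi\,dz$. So integration against $\psi$ maps $X$ continuously into $L^2((0,T);H^{-1}_\loc(\R))$. It also commutes with multiplication by elements of $\mathcal B$.

Since $\psi_t=-i\psi_{zz}$, we have $iw_t+w_{yy}=G$, which is (P1). Properties (P2) and (P3) follow from \eqref{e:limit} and the lower bound for $\mathsf b$. The function $t\mapsto\ip{v(t)}{\psi(t)\otimes\phi_0}$ is continuous and nonzero at $t_0$, so $w\ne0$. This proves Proposition \ref{p:limit}. \qed

\section{Proof of Proposition \ref{p:unique}}\label{s:unique}

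Let $w$ be a transversal profile. By (P1), we may take $w$ to be continuous in $t$ with values in $\mathcal D'(\R)$. We show that every nonempty open interval $J_0\subset(0,T)$ contains a nonempty open interval $J$ with $w=0$ on $J\times\R$. By continuity this gives $w=0$.

\subsection{Vanishing on a rectangle}
For almost every $t$, the function $\mathsf b(t,\cdot)$ is smooth, has a fixed Lipschitz constant, and is at least $c/(2L_1)$ at some point of $[-L_1,L_1]$. Hence there are finitely many nonempty bounded open intervals $I_1,\dots,I_m$ such that, for almost every $t$, $\mathsf b(t,\cdot)$ is positive on one of them. Since $\mathsf bw=0$, the sets
\[
Z_k=\{t\in(0,T):w(t)=0\text{ on }I_k\}
\]
cover almost all of $(0,T)$. They are closed in $(0,T)$ and finite in number, so they cover all of it. One of them therefore contains a nonempty open interval $J\subset J_0$. With $I=I_k$, we have
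\begin{equation}\label{e:rect}
w=0\quad\text{on }J\times I .
\end{equation}

\subsection{Gain of regularity}

\begin{lemma}\label{l:ode}
Let $I\subset\Omega'\Subset\Omega$ be nonempty bounded open intervals, and let $\sigma\in\{0,1\}$. There is $C$ with the following property. If $\tau\in\R$, if $f$ and $g=f''-\tau f$ belong to $H^{\sigma-1}(\Omega)$, and if $f=0$ on $I$, then
\[
\norm f_{H^\sigma(\Omega')}\le C\big(\norm g_{H^{\sigma-1}(\Omega)}+\norm f_{H^{\sigma-1}(\Omega)}\big).
\]
\end{lemma}

\begin{proof}
Suppose $\tau\ge-1$. Take $\chi\in C_c^\infty(\Omega)$ equal to $1$ on $\Omega'$. Then
\[
(\p_y^2-\tau-2)(\chi f)=\chi g-2\chi f+2(\chi'f)'-\chi''f\in H^{\sigma-2}(\R).
\]
The operator on the left has an inverse from $H^{\sigma-2}$ to $H^\sigma$ of norm at most $1$, and the estimate follows.

Suppose $\tau=-k^2$ with $k>1$. Fix $y_0<y_1$ in $I$. Take $\chi\in C_c^\infty(\Omega)$ vanishing for $y\le y_0$ and equal to $1$ on $\Omega'\cap\{y\ge y_1\}$. Let $K(y)=\mathbf 1_{y>0}\,k^{-1}\sin ky$. Both $f$ and $g$ vanish on $I$, so uniqueness for the ordinary differential equation gives
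\[
f=K*(\chi g)\quad\text{on }\Omega'\cap\{y>y_0\}.
\]
Note that $|K|\le1$ and $|K'|\le1$. If $\sigma=1$, this bounds $f$ and $f'$ by $\norm{\chi g}_{L^1}$. If $\sigma=0$, write $\chi g=g_0+g_1'$, where $g_0,g_1$ are supported in $\Omega$ and have $L^2$ norms at most $C\norm g_{H^{-1}(\Omega)}$. Then $f=K*g_0+K'*g_1$ is bounded by $C\norm g_{H^{-1}(\Omega)}$. The part of $\Omega'$ to the left is treated in the same way.
\end{proof}

Let $\vartheta\in C_c^\infty(J)$. Then
\[
(i\p_t+\p_y^2)(\vartheta w)=\vartheta G+i\vartheta'w .
\]
Take the Fourier transform in $t$. By \eqref{e:rect}, Lemma \ref{l:ode} applies with $\sigma=0$ for almost every value $\tau$ of the dual variable. Plancherel's theorem gives $w\in L^2_\loc(J\times\R)$.

Now let $q$ be a weak-$*$ limit point of $(q_j)$. By (P2),
\begin{equation}\label{e:qw}
iw_t+w_{yy}=qw\quad\text{on }J\times\R,\qquad|q|\le M .
\end{equation}
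In particular $G\in L^2_\loc(J\times\R)$. Repeating the argument with $\sigma=1$ gives $w_y\in L^2_\loc(J\times\R)$.

\subsection{A Carleman estimate}
Translate so that $0\in I$. By symmetry it suffices to show that $w=0$ for $t\in J$ and $y>0$. By \eqref{e:rect}, we may replace $w$ with $\mathbf 1_{y>0}w$ in \eqref{e:qw}. Fix $t_0\in J$ and $Y>2$, and put
\[
\Phi(t,y)=(Y-y)^2-B(t-t_0)^2 .
\]
Choose $B$ so large that $\{\Phi\ge1,\ 0\le y<Y\}$ is a compact subset of $J\times\R$. On this set $y\le Y-1$.

Let $P=i\p_t+\p_y^2$ and $\gamma>0$. We have $e^{\gamma\Phi}Pe^{-\gamma\Phi}=S+A$, where
\[
S=i\p_t+\p_y^2+\gamma^2\Phi_y^2,\qquad A=-i\gamma\Phi_t-2\gamma\Phi_y\p_y-\gamma\Phi_{yy}.
\]
Here $S$ is symmetric, $A$ is antisymmetric, and
\[
[S,A]=-8\gamma\p_y^2+32\gamma^3(Y-y)^2-2B\gamma .
\]
For test functions $g$ we have $\norm{(S+A)g}^2\ge([S,A]g,g)_{L^2}$. So for large $\gamma$ and test functions $h$ supported in $\{y\le Y-\frac12\}$,
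\begin{equation}\label{e:carleman}
\gamma^{3/2}\norm{e^{\gamma\Phi}h}_{L^2}\le\norm{e^{\gamma\Phi}Ph}_{L^2}.
\end{equation}
By mollification, \eqref{e:carleman} holds for all $h\in L^2$ with compact support in $\{y\le Y-1\}$ and $Ph\in L^2$.

Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Take $h=\mathbf 1_{y<Y}\,\chi(\Phi)w$. Since $w,w_y\in L^2_\loc$, equation \eqref{e:qw} shows that $Ph-qh$ is in $L^2$ and is supported in $\{\Phi\le2\}$. Hence
\[
(\gamma^{3/2}-M)\norm{e^{\gamma\Phi}h}_{L^2}\le Ce^{2\gamma}.
\]
Letting $\gamma\to\infty$ gives $w=0$ on $\{\Phi>2,\ y<Y\}$. This set is a neighborhood of $\{t_0\}\times(0,Y-2)$. Since $t_0$ and $Y$ are arbitrary, Proposition \ref{p:unique} is proved. \qed

\section{Proof of Theorem \ref{thm:counter}}\label{s:counter}

Let $\T=\R/2\pi\mathbb Z$ and $K=\T\setminus(0,\ell)$.

\begin{proposition}\label{p:torus}
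There is $M$ with the following property. For every $j\ge1$ and all sufficiently large integers $\lambda$, there are a real $V_\lambda\in C^\infty(\T^2)$ and $u_\lambda\in C^\infty(\T^2)$, supported in $(\T\times K)\cup(K\times\T)$, such that $\norm{V_\lambda}_{L^\infty}\le M$ and
\[
1\le\norm{u_\lambda}_{L^2}\le M,\quad\norm{u_\lambda}_{H^1}\le M\lambda,\quad\norm{(-\Delta+V_\lambda-\lambda^2)u_\lambda}_{L^2}\le C_j\lambda^{-j}.
\]
\end{proposition}

In particular, the observability constant on $\T^2$ from \cite{BBZ13} cannot be bounded in terms of $\norm V_{L^\infty}$ alone.

\subsection{Amplitudes and potentials}
For $m\in\mathbb Z$ let $k_m=(m,1-m)$ and $e_m=e^{i\lambda k_m\cdot x}$. Then
\begin{equation}\label{e:modes}
(-\Delta-\lambda^2)(Ae_m)=\big(2m(m-1)\lambda^2A-2i\lambda k_m\cdot\nabla A-\Delta A\big)e_m .
\end{equation}
The two beams are $m=1$ and $m=0$, for which the leading term vanishes.

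Let $\mathcal S$ be the space of finitely supported sequences $A=(A_m)$ in $C^\infty(\T^2)$, independent of $\lambda$, such that
\begin{itemize}
\item $A_{1-m}(x_1,x_2)=A_m(x_2,x_1)$ for all $m$;
\item $A_1$ is supported in $\T\times K$, and $A_m$ is supported in $K\times K$ for $m\ne0,1$.
\end{itemize}
Write $[A]=\sum_mA_me_m$. Each of the three operators on amplitudes in \eqref{e:modes} preserves $\mathcal S$.

Let $\mathcal W$ be the set of smooth functions $W$ supported in $K\times K$ with $W(x_2,x_1)=\overline{W(x_1,x_2)}$. For $W\in\mathcal W$ define the real potential
\[
V_W=We^{i\lambda(x_1-x_2)}+\overline We^{-i\lambda(x_1-x_2)} .
\]
Then $V_W[A]=[W\star A]$, where $(W\star A)_m=WA_{m-1}+\overline WA_{m+1}$. Moreover $W\star A\in\mathcal S$.

Fix a real $\phi\in C^\infty(\T)$, supported in $K$, with $\int\phi^2=1$. Define $A^0\in\mathcal S$ by $A^0_1=\phi(x_2)$, $A^0_0=\phi(x_1)$, and $A^0_m=0$ otherwise.

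\subsection{Proof of Proposition \ref{p:torus}}
By induction on $j\ge0$ we construct finite sums
\[
u=[A^0]+\sum_{l\ge1}\lambda^{-l}[A^l],\qquad V=\sum_{0\le l<j}\lambda^{-l}V_{W^l},
\]
with $A^l\in\mathcal S$ and $W^l\in\mathcal W$, such that
\begin{equation}\label{e:residual}
(-\Delta+V-\lambda^2)u=\sum_{l\ge j}\lambda^{-l}[R^l],\qquad R^l\in\mathcal S,
\end{equation}
where the last sum is also finite. For $j=0$, take $u=[A^0]$ and $V=0$, and use \eqref{e:modes}.

Assume \eqref{e:residual}. Write $R=R^j$ and put
\[
h(x_2)=-\int_\T R_1(x_1,x_2)\,dx_1 .
\]
This function is supported in $K$. We claim that $\int h\phi$ is real. The $L^2$ inner product of the left side of \eqref{e:residual} with $u$ is real, because $V$ is real. Multiply it by $\lambda^j$ and let $\lambda\to\infty$. Terms with different indices $m$ oscillate and tend to zero, so the limit is
\[
\iint R_1\phi(x_2)+\iint R_0\phi(x_1)=-2\int h\phi .
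\]
This proves the claim. Consequently
\[
W=\phi(x_1)h(x_2)+\overline{h(x_1)}\phi(x_2)-\Big(\int h\phi\Big)\phi(x_1)\phi(x_2)
\]
belongs to $\mathcal W$ and satisfies $\int_\T W(x_1,x_2)\phi(x_1)\,dx_1=h(x_2)$.

Let $R'=R+W\star A^0$. Then $R_1'=R_1+W\phi(x_1)$ has mean zero in $x_1$ for every $x_2$. So we may define $B,D\in\mathcal S$ by
\[
B_1=\frac1{2i}\int_0^{x_1}R'_1(s,x_2)\,ds,\qquad D_m=-\frac{R'_m}{2m(m-1)}\quad(m\ne0,1),
\]
with $B_0$ given by the symmetry and all other entries zero. Add $\lambda^{-j}V_W$ to $V$, and add $\lambda^{-j-1}[B]+\lambda^{-j-2}[D]$ to $u$. By \eqref{e:modes}, no term of order $\lambda^{-j+1}$ appears. The coefficient of $\lambda^{-j}e_m$ in the new residual is
\[
R'_m-2ik_m\cdot\nabla B_m+2m(m-1)D_m=0 .
\]
All remaining terms have the form required by \eqref{e:residual} with $j+1$ in place of $j$. This completes the induction.

The leading terms $A^0$ and $W^0$ do not depend on $j$. As $\lambda\to\infty$,
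\[
\norm V_{L^\infty}\le2\norm{W^0}_{L^\infty}+o(1),\qquad\norm u_{L^2}^2\to4\pi,\qquad\lambda^{-2}\norm u_{H^1}^2\to4\pi .
\]
The proposition follows. \qed

\subsection{Passing to Euclidean space}
Fix a nonzero $\chi\in C_c^\infty(B(0,1))$. Fix also $\chi_1\in C_c^\infty(B(0,2))$ with values in $[0,1]$ and equal to $1$ on $B(0,1)$. For each $N$, apply Proposition \ref{p:torus} with $j=N+1$ and a large $\lambda=\lambda_N\ge N$, and let $R_N=\lambda_N^{N+2}$. Choose centers $c_N$ so that the balls $B(c_N,2R_N)$ are disjoint. Define
\[
V(x)=\sum_N\chi_1\Big(\frac{x-c_N}{R_N}\Big)V_{\lambda_N}(x_1,x_2),\qquad g_N(x)=\chi\Big(\frac{x-c_N}{R_N}\Big)u_{\lambda_N}(x_1,x_2).
\]
Then $V$ is smooth and bounded, $g_N=0$ on $E$, and $\norm{g_N}\ge cR_N^{d/2}$. Derivatives falling on the cutoff contribute at most $C\lambda_NR_N^{-1}R_N^{d/2}$ to $\norm{(H-\lambda_N^2)g_N}$. So if $\lambda_N$ is large enough, $f_N=g_N/\norm{g_N}$ has the stated properties.

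Suppose $a$ vanishes outside $E$. We have $\norm{e^{-itH}f_N-e^{-it\lambda_N^2}f_N}\le t\lambda_N^{-N}$ and $af_N=0$. Hence the integral in \eqref{e:ob} is at most $T^3\lambda_N^{-2N}$. On the other hand $\norm{f_N}_{H^1}\le C\lambda_N$, so $\norm{f_N}_{H^{-k}}\ge c_k\lambda_N^{-k}$. Thus \eqref{e:ob} fails for every $T$ and $k$.

Finally, add a constant $c_0$ to $V$ so that $\inf V>0$, and let $\nu_N^2=\lambda_N^2+c_0$. The function $e^{i\nu_Nt}f_N$ solves the damped equation up to an error of norm at most $\lambda_N^{-N}$. The damped evolution is a contraction in the energy norm. So at time $t=\lambda_N^N$, the exact solution with the same data has energy norm at least $\nu_N-1$. The data have norm $O(\lambda_N^2)$ in $H^2\times H^1$. The ratio of these norms is at least $ct^{-1/N}$, which excludes every polynomial rate. \qed

\section{Fractional case}\label{s:frac}

For $s>0$ write $H_s=(-\Delta)^s+V$, where $V$ is bounded and real.

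\begin{proposition}\label{p:low}
Let $s>0$ and $d\ge1$, and let $a:\R^d\to[0,1]$ be uniformly continuous and relatively dense. For every $\lambda_0$ there is $C$ such that
\[
\norm f\le C\norm{a^{1/2}f}+C\norm{(H_s-\lambda)f},\qquad f\in H^{2s},\ |\lambda|\le\lambda_0 .
\]
\end{proposition}

\begin{proof}
Let $b$ be as in Lemma \ref{l:b}. If the estimate fails, there are $|\lambda_n|\le\lambda_0$, $\kappa_n\to0$ and $f_n$ with
\[
\norm{f_n}=1,\qquad\norm{bf_n}+\norm{g_n}\le\kappa_n,\qquad g_n:=(H_s-\lambda_n)f_n .
\]
Let $\varphi(x)=e^{-|x|^2}$ and $\varrho(x)=(1+|x|)^{-d-s}$. The $f_n$ are bounded in $H^{2s}$, so $\norm{f_n*\varphi}\ge c>0$. Integrating both sides of the next inequality over the base point, we find $x_n$ with $\alpha_n=|f_n*\varphi(x_n)|>0$ and
\[
\int\varrho(x-x_n)\big(|f_n|^2+\kappa_n^{-2}|bf_n|^2+\kappa_n^{-2}|g_n|^2\big)\,dx\le C\alpha_n^2 .
\]
Let $v_n=\alpha_n^{-1}f_n(\cdot+x_n)$. Along a subsequence, $v_n\rightharpoonup v$ in $L^2(\varrho\,dx)$. Then $|\int v\varphi|=1$, so $v\ne0$. Along a further subsequence there is a fixed ball $B$ on which $b(\cdot+x_n)=1$. So $v_n\to0$ in $L^2(B)$. Since $V$ is bounded, the equation gives $(-\Delta)^sv_n\to0$ in $L^2(B)$ as well.

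Suppose $s$ is an integer. Interior elliptic estimates bound $v_n$ in $H^{2s}_\loc$. Hence $v\in H^{2s}_\loc$, $|\Delta^sv|\le C|v|$, and $v=0$ on $B$. Solutions of this inequality that vanish on an open set vanish identically \cite{Pro60}. This contradicts $v\ne0$.

Suppose $s$ is not an integer, and put $\nu=d+2s$. For $\phi\in C_c^\infty(B)$, the function $(-\Delta)^s\phi$ is bounded. Outside $B$ it equals $c_{d,s}\,\phi*|\cdot|^{-\nu}$, with $c_{d,s}\ne0$. In particular it lies in $L^2(\varrho^{-1}dx)$. Passing to the limit, and using $v=0$ on $B$, we get
\[
\int v(y)|x-y|^{-\nu}\,dy=0,\qquad x\in B .
\]
The integral converges absolutely by Cauchy--Schwarz. For $p\ge\nu$ we have $\Delta|x|^{-p}=p(p+2-d)|x|^{-p-2}$, with nonzero coefficient. So the same identity holds with $\nu+2k$ in place of $\nu$, for every integer $k\ge0$.

Fix $x\in B$. The function $|x-y|^{-2}$ is bounded on the support of $v$. By the Weierstrass theorem,
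\[
\int v(y)|x-y|^{-\nu}\,G(|x-y|^{-2})\,dy=0
\]
for every continuous $G$ on $[0,\infty)$. Taking $G(\sigma)=\sigma^{-\nu/2}e^{-1/\sigma}$ gives $v*\varphi=0$ on $B$. Since $v*\varphi$ is real analytic, it vanishes everywhere. This contradicts $|v*\varphi(0)|=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:frac}]
Let $s=(\beta+1)/2$. In both cases there is $\ep>0$ such that, for large $\lambda$,
\begin{equation}\label{e:high}
\norm f\le C\norm{a^{1/2}f}+C\lambda^{-\ep}\norm{((-\Delta)^s-\lambda)f}.
\end{equation}
In case (i) this is proved in \cite[Section 2]{GK26}. In case (ii), Corollary \ref{c:main}(a) with $V=0$ controls the part of $f$ with frequencies in $\{||\xi|^2-\lambda^{1/s}|\le\delta\}$. Outside that set, $||\xi|^{2s}-\lambda|\ge c\lambda^{1-1/s}$. The triangle inequality then gives \eqref{e:high} with $\ep=1-1/s$.

For large $\lambda$, the term $C\lambda^{-\ep}\norm{Vf}$ can be absorbed, so $(-\Delta)^s$ may be replaced by $H_s$ in \eqref{e:high}. For $\lambda\le-2\norm V_{L^\infty}-1$ we have $\norm f\le2|\lambda|^{-1}\norm{(H_s-\lambda)f}$. Proposition \ref{p:low} covers the remaining values of $\lambda$. Thus, for some $\ep'\in(0,1]$ and all $\lambda\in\R$,
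\[
\norm f^2\le C\norm{a^{1/2}f}^2+C(1+|\lambda|)^{-\ep'}\norm{(H_s-\lambda)f}^2 .
\]
By \cite[Theorem 7]{GK26}, such an estimate, for a semibounded self-adjoint operator and a bounded observation operator, implies observability in every time.
\end{proof}

\appendix
\section{Observability estimate to spectral inequality and decay}

\begin{proof}[Proof of Corollary \ref{c:main}]
(a) For $f$ in the stated range and $0\le t\le1$ we have $\norm{e^{-itH}f-e^{-it\lambda}f}\le\delta\norm f$. Theorem \ref{thm:main} with $T=1$ gives
\[
\norm f^2\le2C\norm{a^{1/2}f}^2+2C\delta^2\norm f^2 .
\]
Choose $\delta$ so that $2C\delta^2\le\frac12$.

(b) We use the standard argument from \cite{AL14,CPSST23}. Give $H^1\times L^2$ the norm $\norm{(f,g)}^2=\norm{H^{1/2}f}^2+\norm g^2$. Let
\[
\mathcal A_0(f,g)=(g,-Hf),\qquad\mathcal A(f,g)=(g,-Hf-ag).
\]
For $\nu\in\R$, let $\Pi$ be the spectral projector of $-i\mathcal A_0$ onto the interval with center $\nu$ and radius $c_1/(1+|\nu|)$. Suppose $c_1$ is small and $(f,g)$ is in the range of $\Pi$. Then $g=\pm iH^{1/2}f$, and part (a) applies to $g$ with $\lambda=\nu^2$. Splitting a general $U=(f,g)\in H^2\times H^1$ as $\Pi U+(1-\Pi)U$, we obtain
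\[
\norm U\le C\norm{a^{1/2}g}+C(1+|\nu|)\norm{(\mathcal A_0-i\nu)U}.
\]
Let $Y=(\mathcal A-i\nu)U$. Then $\norm{a^{1/2}g}^2=-\operatorname{Re}(Y,U)\le\norm Y\norm U$. Therefore
\[
\norm U\le C(1+|\nu|)\big(\norm Y+\norm Y^{1/2}\norm U^{1/2}\big),
\]
and so $\norm U\le C(1+|\nu|)^2\norm Y$.

The operator $\mathcal A$ generates a contraction semigroup, so any spectrum on $i\R$ would consist of approximate eigenvalues. Hence there is none, and $\norm{(\mathcal A-i\nu)^{-1}}\le C(1+|\nu|)^2$. For a bounded semigroup on a Hilbert space, this resolvent bound implies $\norm{e^{t\mathcal A}\mathcal A^{-1}}=O(t^{-1/2})$ by \cite[Theorem 2.4]{BT10}.
\end{proof}

\end{document}
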